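\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\w}{\mathbf w}
\newcommand{\z}{\mathbf z}
\newcommand{\F}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On delocalization in the six-vertex model at nonzero slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for all weights with $\Delta<1$ and every nonzero slope in $(-1,1)^2$, the six-vertex model has a translation invariant Gibbs measure of that slope whose height function has logarithmic variance, and we identify the constant. For limits of cylinders with nonzero flux we also prove that the covariance converges to that of a Gaussian free field, and that the field itself converges when $c\ge\max(a,b)$.

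The proof matches a local sum rule with the asymptotics of overlaps of Bethe vectors. The Yang--Baxter equation then carries the result from the cylinder to all slopes.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Background and main results}
A \emph{height function} is a map $h\colon\mathbb Z^2\to\mathbb Z$, taken modulo constants, whose increment along each edge is $\pm1$. Such maps encode the orientations of the dual lattice that obey the ice rule. In the \emph{six-vertex model} with weights $a,b,c>0$, the unit square with lower left corner $z$ has weight $a$ if $h(z)\ne h(z+e_1+e_2)$, weight $b$ if $h(z+e_1)\ne h(z+e_2)$, and weight $c$ otherwise. The \emph{slope} of a translation invariant Gibbs measure is the mean gradient of $h$. We assume throughout that
\[
\Delta=\frac{a^2+b^2-c^2}{2ab}<1 .
\]

Much is known at slope zero. For $a=b=1$, Lis \cite{Lis} constructed an ergodic limit of the torus measures when $c\in[\sqrt3,2]$, and proved that the height has unbounded variance when $c\in[\sqrt{2+\sqrt2},2]$. Logarithmic growth for $c\in[1,2]$ was obtained in \cite{DKMO}, and delocalization for $\max(a,b)\le c\le a+b$ in \cite{GL}. For $c>a+b$ the height is localized \cite{DGHMT,GP}. Convergence to the Gaussian free field was recently proved for $-1\le\Delta\le-\frac12$ in \cite{DKLM}, and for $a=b=1$, $0<c\le2$ in \cite{OAI}. Domains are treated in \cite{ADHLM}.

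At a nonzero slope one expects a free field for all $\Delta<1$, with variance given by the dressed charge of the Bethe ansatz \cite{Hal,BIK}. To our knowledge, the variance asymptotics have been established only at the free fermion point $\Delta=0$ \cite{KOS} and in a small neighborhood of it \cite{GMT}. For square ice, qualitative roughness follows from \cite{She}, and an approach to sloped boundary conditions by crossing estimates is proposed in \cite{Rig}. In this article we treat all $\Delta<1$ and all nonzero slopes in $(-1,1)^2$.

Let $[x]$ stand for $\sin x$, $x$ or $\sinh x$ according as $\Delta>-1$, $\Delta=-1$ or $\Delta<-1$. Up to a common factor,
\[
(a,b,c)=([\gamma-u],[u],[\gamma]),\qquad 0<u<\gamma,
\]
where $\gamma$ depends only on $\Delta$ (with $\gamma<\pi$ in the first case and $\gamma=1$ in the second). Put $\ct x=\frac{d}{dx}\log[x]$ and
\[
\mathsf t(x)=\ct x+\ct(\gamma-x),\quad K(\lambda)=\frac{\mathsf t(i\lambda)+\mathsf t(-i\lambda)}{2\pi},\quad F_u(\lambda)=\mathsf t(\tfrac\gamma2-u+i\lambda).
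\]
Let $q_*=\pi/2$ if $\Delta<-1$ and $q_*=\infty$ otherwise. Given $q\in(0,q_*)$, the \emph{dressing} of a function $F$ is the solution of $F^\dr+\int_{-q}^qK(\cdot-\lambda)F^\dr(\lambda)\,d\lambda=F$. We set
\begin{equation}\label{eq:def}
Z=1^\dr(q),\qquad \kappa=\frac{4Z^2}{\pi^2},\qquad \omega(u)=\frac{F_u^\dr(-q)}{F_0^\dr(q)},\qquad s(u)=1-\frac1\pi\int_{-q}^qF_u^\dr .
\end{equation}
The last two formulas apply for $|\Re u|<\gamma/2$ and are continued analytically to $[0,\gamma]$. We will see that $\kappa>0$, that $\Im\omega>0$ on $(0,\gamma)$, and that $s(\gamma-u)=-s(u)$. We extend $s$ to $\mathbb R$ by $s(\alpha+\gamma)=-s(\alpha)$. The map $q\mapsto m=s(0)$ is a decreasing bijection from $(0,q_*)$ to $(0,1)$ \cite{YY,Koz}.

For $L$ even, let $\mu_L$ be the model on the infinite cylinder with $h(z+Le_1)=h(z)+L-2n$. This is the limit of long tori conditioned on that flux. We write $V(z)=\Var_\mu[h(z)-h(0)]$ and $\bar h=h-\E h$, where $h(0)=0$.

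\begin{theorem}\label{thm:gff}
Let $\Delta<1$ and $m\in(0,1)$, and let $\mu$ be any limit point of $\mu_L$ as $L\to\infty$ with $1-2n/L\to m$. Then $\mu$ has slope $(m,s(u))$, and the following hold.
\begin{itemize}
\item[$(i)$] $V(z)=\kappa\log|z|+O(\sqrt{\log|z|})$ as $|z|\to\infty$.
\item[$(ii)$] For $\varphi\in C_c^\infty(\mathbb R^2)$ of integral zero, the variance of $\int\bar h(\lfloor Rz\rfloor)\varphi(z)\,dz$ tends, as $R\to\infty$, to
\[
-\frac\kappa2\iint\varphi(x,y)\varphi(x',y')\log|x-x'+\omega(u)(y-y')|\,dx\,dy\,dx'\,dy' .
\]
\item[$(iii)$] If $c\ge\max(a,b)$, these variables are asymptotically Gaussian. In other words, the height function converges to a Gaussian free field.
\end{itemize}
\end{theorem}

For $a=b=1$ this gives the free field at slope $(m,0)$ for every $c\ge1$, including the range $c>2$ where the flat surface is localized. The second result covers all slopes.

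\begin{theorem}[Delocalization at every nonzero slope]\label{thm:deloc}
Let $\Delta<1$ and $\mathbf s\in(-1,1)^2\setminus\{0\}$. Then $\mathbf s=(s(\alpha),s(\alpha+u))$ for some $q$ and $\alpha$, and there is a translation invariant Gibbs measure $\mu$ of slope $\mathbf s$ with the following properties.
\begin{itemize}
\item[$(i)$] $V(z)=\kappa\log|z|+O(\sqrt{\log|z|})$ in two opposite closed quadrants, and in particular along both axes.
\item[$(ii)$] In the whole plane $V(z)=O(\log|z|)$, and
\[
R^{-2}\sum_{|z|\le R}|V(z)-\kappa\log R|=O\big((\log R)^{3/4}\big).
\]
\item[$(iii)$] Almost every ergodic component of $\mu$ has slope $\mathbf s$ and unbounded variance.
\end{itemize}
\end{theorem}

For $a=b=1$, Theorem~\ref{thm:deloc} and \cite{OAI} together give a delocalized Gibbs measure for every $c>0$ and every slope in $(-1,1)^2$, apart from the localized case of slope zero and $c>2$.

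The full conjecture is that each nonzero slope carries a unique ergodic Gibbs measure, and that it converges to the free field. We fall short of this in three ways. We do not prove uniqueness. We obtain the free field only in the setting of Theorem~\ref{thm:gff}$(iii)$. For a general slope, the asymptotics in the two remaining quadrants are proved only on average.

\subsection*{Outline of the approach}
Height variances on the cylinder are integrals against the spectral measure of a vector $\Psi$, the derivative of the leading eigenvector of the transfer matrix with respect to a twist. Differentiating in the parameters of the columns gives a second vector $\Phi$, which plays the role of the harmonic conjugate of the height. We compute $\|\Psi\|^2$ and $\|\Phi\|^2$ up to $O(1)$ from Slavnov's determinant, and their scalar product at each momentum $k$ from a local commutator. The Cauchy--Schwarz inequality turns out to be saturated:
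\[
\|\Phi-\sgn(k)\Psi\|^2=O(1),\qquad\text{while}\qquad\|\Psi\|^2=\tfrac\kappa2\log L+O(1).
\]
This is a Cauchy--Riemann equation whose error is summable over scales, so it survives the limit $L\to\infty$. No description of the excited Bethe states is needed.

The same relation makes the field Gaussian on a horizontal line. Positive association is used only to pass from lines to the plane. For Theorem~\ref{thm:deloc} we let rows with parameters $\alpha$ and $\alpha+u$ cross. Their crossings form a six-vertex model with parameter $u$, and its slope takes every nonzero value as $q$ and $\alpha$ vary.

Several ingredients come from earlier work. Spectral measures of transfer matrices are central in \cite{DKLM}. At slope zero, \cite{OAI} uses commuting rows and Slavnov's formula, and fixes the variance by matching a stiffness bound with an overlap bound. The expansion in replaced Bethe roots is that of \cite{KMT}, and twisted overlaps were analyzed in \cite{KKMST}. The link between column parameters and currents appears in \cite{Poz}. Exchanging rows goes back to \cite{Bax}; see also \cite{DLM}.

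\section{The transfer matrix representation of height correlations}\label{sec:transfer}

From now on $L$ is even and large, and $1-2n/L\to m\in(0,1)$. Constants implicit in $O(\cdot)$ and $\lesssim$ do not depend on $L$.

A horizontal line of heights is encoded by the increments $\sigma_x=h(x)-h(x-1)$, $x\in\mathbb Z/L\mathbb Z$, which we view as diagonal operators on $(\mathbb C^2)^{\otimes L}$. We work in the sector with $n$ negative increments. The scalar product $(\cdot,\cdot)$ is linear in its second argument. The matrix
\[
\mathsf R(u)=\begin{pmatrix}[\gamma-u]&0&0&0\\0&[u]&[\gamma]&0\\0&[\gamma]&[u]&0\\0&0&0&[\gamma-u]\end{pmatrix}
\]
maps the increments on the right and bottom sides of a square to those on the left and top. Let $\check{\mathsf R}$ be its product with the flip. For a twist $\phi$ and column parameters $\xi_1,\dots,\xi_L$, and with $*$ an auxiliary copy of $\mathbb C^2$, set
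\[
\mathsf R_{*1}(u-\xi_1)\cdots\mathsf R_{*L}(u-\xi_L)=\begin{pmatrix}A(u)&B(u)\\C(u)&D(u)\end{pmatrix},\qquad T(u)=e^\phi A(u)+e^{-\phi}D(u).
\]
By the Yang--Baxter equation the $T(u)$ commute. For imaginary $\phi$ and $\xi$, reflecting a row gives $A(u)^*=D(\gamma-\bar u)$ and $T(u)^*=T(\gamma-\bar u)$, so the $T(u)$ are normal.

Unless we say otherwise, $\phi$ and $\xi$ are set to zero after any differentiation. The matrices $T(u)$, $0<u<\gamma$, then share a unit Perron--Frobenius vector $\Omega$, with eigenvalue $\Lambda(u)$. We write $\langle O\rangle=(\Omega,O\Omega)$ and $\tau(u)=T(u)/\Lambda(u)$. Thus $\|\tau(u)\|\le1$ on $[0,\gamma]$. The operator $\tau(0)=e^{ik}$, $k\in(-\pi,\pi]$, is the shift taking $O_x\Omega$ to $O_{x-1}\Omega$, and $\Pi_k$ denotes the projection on momentum $k$.

Derivatives of $\Omega$ are always projected on $\Omega^\perp$. Let $\Psi=\partial_\phi\Omega$, and let $\nu$ be its spectral measure for the family $\tau(\cdot)$. With $s_L=\partial_\phi\log\Lambda$, differentiating the eigenvalue equation gives
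\begin{equation}\label{eq:first}
(1-\tau(u))\Psi=\Big(\frac{A(u)-D(u)}{\Lambda(u)}-s_L(u)\Big)\Omega .
\end{equation}
The operator $A-D$ inserts a vertical increment in a row. At $u=0$ the right side is $(\sigma_0-\langle\sigma_0\rangle)\Omega$. Hence for $g$ of sum zero,
\begin{equation}\label{eq:line}
\sum_xg(x)\bar h(x,0)\,\Omega=\sum_xg(x)e^{-ikx}\Psi .
\end{equation}

\begin{lemma}\label{lem:var}
Let the rows of the cylinder have arbitrary parameters in $(0,\gamma)$. Suppose that $z'$ is reached from $z$ by a horizontal displacement $x$ and by crossing upwards rows with parameters $u_1,\dots,u_y$. Then $h(z')-h(z)$ has mean $xs_L(0)+\sum_js_L(u_j)$ and variance
\[
2\int\Re\Big(1-e^{ikx}\prod_j\tau(u_j)\Big)d\nu+\sum_j\partial_\phi^2\log\Lambda(u_j).
\]
\end{lemma}

\begin{proof}
We mark the twist by a subscript. The expectation of $e^{\phi(h(z')-h(z))}$ is proportional to $\langle T_\phi(0)^x\prod_jT_\phi(u_j)\rangle$. For imaginary $\phi$, the component of $\Omega$ orthogonal to $\Omega_\phi$ is $-\phi\Psi+O(\phi^2)$. So the last expression equals
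\[
\Lambda_\phi(0)^x\prod_j\Lambda_\phi(u_j)\Big(1+\phi^2\int\Big(1-e^{ikx}\prod_j\tau(u_j)\Big)d\nu+O(\phi^3)\Big).
\]
Take logarithms, and note that $\log\Lambda_\phi(0)$ is affine in $\phi$ because $T_\phi(0)^L\propto e^{\phi(L-2n)}$.
\end{proof}

We now differentiate in the column parameters, taken small and imaginary. Suitably normalized, $\check{\mathsf R}_{x,x+1}(\xi_x-\xi_{x+1})$ is unitary, fixes the all-plus vector, and intertwines the operators $A,B,C,D$ of two chains that differ by the exchange of $\xi_x$ and $\xi_{x+1}$. We use these maps to identify all orderings of the sites. Let $\Psi^{[x]}$ be the derivative of $\Omega$ in $\xi_x$, computed in an ordering where $\xi_x$ comes last. The order of the other sites does not matter, since their exchanges do not involve $\xi_x$.

\begin{lemma}\label{lem:Xi}
There is a vector $\Xi\perp\Omega$, analytic in $\xi$ near $0$, such that $\Psi_u:=(1-\tau(u))\Xi$ satisfies $\Psi_{\xi_x}=\Psi^{[x]}$ for all $x$.
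\end{lemma}

\begin{proof}
Since $\mathsf R(0)$ is a multiple of the flip, $T(\xi_L)$ is a multiple of the map that moves the last site to the front by exchanges and then relabels the sites cyclically. The relabeling does not depend on $\xi$. Therefore, in the standard ordering,
\begin{equation}\label{eq:cyc}
\partial_{\xi_{L-1}}\Omega=\tau(\xi_L)\Psi^{[L-1]} .
\end{equation}
The vector $(\partial_{\xi_{L-1}}+\partial_{\xi_L})\Omega$ is the same for both orders of the last two sites, as their exchange depends only on $\xi_{L-1}-\xi_L$. Any two sites can be put last, so \eqref{eq:cyc} gives $(1-\tau(\xi_{x'}))\Psi^{[x]}=(1-\tau(\xi_x))\Psi^{[x']}$. It follows that we can take
\[
\Xi=-\Big(\frac{\tau(\xi_1)-\tau(\xi_2)}{\xi_1-\xi_2}\Big)^{-1}\frac{\Psi^{[1]}-\Psi^{[2]}}{\xi_1-\xi_2}.
\]
Both quotients are analytic. At $\xi=0$ the first is $\tau'(0)$, which is invertible on $\Omega^\perp$ by the Perron--Frobenius theorem applied to the operator $H$ below.
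\end{proof}

Up to an additive constant, $Q_r=(\log\tau)^{(r)}(0)$ is a sum of translates of a local operator commuting with $\sum\sigma_x$ \cite{Lus}. A twist affects only the terms that straddle the bond $\{L,1\}$. We have $\check{\mathsf R}_{x,x+1}(u)\propto e^{u\mathsf h_x+O(u^3)}$ with $\mathsf h_x$ real and symmetric, and
\[
H:=-Q_1=\sum_x(\langle\mathsf h_x\rangle-\mathsf h_x),\qquad Q_2=\sum_x\mathsf j_x,\qquad\mathsf j_x=[\mathsf h_{x-1},\mathsf h_x].
\]
Let $\mathsf o_x=[\sigma_{x+1},\mathsf j_x]-[\sigma_x,\mathsf j_{x+1}]$, and let $\Psi_0'=He^{ik}\Xi$ be the derivative of $\Psi_u$ at $u=0$.

\begin{lemma}[Sum rule]\label{lem:sum}
We have $\mathsf o_1\Omega=-s_L''(0)\Omega+e^{-ik}Q_2\Psi$. Moreover, for $k\ne0$,
\[
\Pi_k\mathsf j_0\Omega=(1-e^{-ik})\Pi_k\Psi_0',\qquad(\Psi,\Pi_k\Psi_0')=\frac{is_L''(0)\sin k}{2L(1-e^{-ik})^2}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf c=[\sigma_1,\mathsf h_1]$. Commuting $\sigma_*$ through the first three factors $\mathsf R_{*x}$ gives
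\[
T(u)^{-1}(A-D)(u)=\sigma_1+u\mathsf c+\tfrac12u^2[\mathsf c,\mathsf h_1+2\mathsf h_2]+O(u^3).
\]
By \eqref{eq:first} this operator maps $\Omega$ to $s_L\Omega+(\tau^{-1}-1)\Psi$. The first order yields $[\mathsf c,\mathsf h_0+\mathsf h_1+\mathsf h_2]\Omega=H\mathsf c\,\Omega=e^{-ik}H^2\Psi$. Subtracting this from the second order and using $[\mathsf c,\mathsf h_2-\mathsf h_0]=-\mathsf o_1$, we get the first identity.

Differentiating the exchange of the last two sites and using \eqref{eq:cyc}, we find that $(e^{ik}-1)\Psi_0=\mathsf h_{-1}\Omega$ modulo $\Omega$. Since $H\mathsf h_{-1}\Omega=(1-e^{ik})\mathsf j_0\Omega$, the second identity follows.

Finally, $\Omega$ is real and $\mathsf j_0$ is real and antisymmetric, so $\langle\sigma_x\mathsf j_0\rangle=\frac12\langle[\sigma_x,\mathsf j_0]\rangle$. This vanishes for $|x|>1$, and it is odd in $x$ by reflection symmetry. At $x=1$ it equals $\langle\mathsf o_1\rangle/4=-s_L''(0)/4$. Hence $L(\sigma_0\Omega,\Pi_k\mathsf j_0\Omega)=\frac i2s_L''(0)\sin k$, and \eqref{eq:line} gives the third identity.
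\end{proof}

\section{Concentration of the spectral measure}

In this section we show that all but a bounded part of $\nu$ lies near the two rays $\log\tau(u)=ik\omega_{\sgn k}(u)$, where $\omega_+(u)=\omega(u)$ and $\omega_-(u)=\overline{\omega(\bar u)}$. We write $\mathsf f=F_0^\dr(q)$, so that $F_u^\dr(\mp q)=\mathsf f\,\omega_\pm(u)$ for $|\Re u|<\gamma/2$.

\subsection{The dressed functions}
The dressing is well defined because the Fourier transform of $K$ is bounded below by a constant larger than $-1$.

\begin{lemma}\label{lem:dress}
The functions $1^\dr$ and $F_0^\dr$ are positive. The functions $\omega$ and $s$ extend holomorphically to a neighborhood of $[0,\gamma]$, with $\omega(\gamma-\bar u)=-\overline{\omega(u)}$ and $s(\gamma-u)=-s(u)$. Moreover $\omega'(0)=i\mathsf v$ with $\mathsf v>0$, and on $(0,\gamma)$,
\begin{equation}\label{eq:sprime}
\Im\omega>0,\qquad s'=-\tfrac2\pi Z\,\mathsf f\,\Im\omega .
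\end{equation}
\end{lemma}

\begin{proof}
Both $\omega$ and $s$ are expressed through $F_u(-q)$ and integrals of $F_u$ against real analytic functions on $[-q,q]$. Deforming the contour continues them across $\frac\gamma2+i(-q,q)$. As $u$ tends to a point $\frac\gamma2+i\lambda$ of this segment from the left, $\Re F_u$ tends to $\pi(\delta_\lambda+K(\cdot-\lambda))$, whose dressing is $\pi\delta_\lambda$. So $\omega$ and $s$ are imaginary on the segment, and Schwarz reflection gives the symmetries. Since $K'$ is odd, the dressing equation implies
\[
\int_{-q}^q(F'G^\dr+G'F^\dr)=F^\dr G^\dr\big|_{-q}^q .
\]
Dressing is a symmetric operation and $\partial_uF_u=iF_u'$, so the choice $G=1$ gives the formula for $s'$.

For the signs we follow \cite{YY}. We work on $\mathbb R$, or on $\mathbb R/\pi\mathbb Z$ if $\Delta<-1$. Call a kernel \emph{unimodal} if it is nonnegative, even, and nonincreasing on $(0,q_*)$. Convolution with such a kernel preserves nonnegative functions, unimodal functions, and odd functions that are nonnegative on $(0,q_*)$.

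If $\Delta\ge0$, then $-K$ is unimodal of mass less than one. The functions $1$ and $F_0$ are positive. The odd functions $-F_0'$ and $-\Im F_u$, $0<u\le\gamma/2$, are positive on $(0,q_*)$. The Neumann series shows that dressing only increases each of these on $(0,q_*)$, which gives the claims.

If $\Delta<0$, rewrite the equation as $F^\dr=(1+K*)^{-1}F+\mathcal R*(\mathbf 1_{|\lambda|>q}F^\dr)$. The Fourier transform gives $(1+K*)^{-1}F_u=2\pi\rho_\infty(\cdot+iu)$, where $\rho_\infty(\lambda)=1/(2\gamma\cosh(\pi\lambda/\gamma))$. For $\Delta<-1$ this function is periodized, and is then a rescaled Jacobi function $\operatorname{dn}$. In either case $\rho_\infty(\cdot+iu)$ has the sign properties just listed for $F_u$. The kernel $\mathcal R$ has mass at most $1/2$, and it is the convolution of $\rho_\infty$ with an explicit unimodal kernel \cite[Section~1]{Koz}. We conclude as before.
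\end{proof}

\subsection{Bethe vectors}
We recall what we need from the algebraic Bethe ansatz \cite{KBI}. For $n$-tuples $\z$ and $\w$, let $|\z\rangle=\prod_jB(z_j)|{+}\cdots{+}\rangle$ and $\langle\w|=\langle{+}\cdots{+}|\prod_jC(w_j)$. Put $f(x,y)=[\gamma-x+y]/[x-y]$ and
\[
\mathsf a(z)=e^\phi\prod_x[\gamma-z+\xi_x],\qquad
\mathfrak a(z)=e^{-2\phi}\prod_x\frac{[z-\xi_x]}{[\gamma-z+\xi_x]}\prod_l\frac{f(z,w_l)}{f(w_l,z)} .
\]
Suppose that $\w$ solves the Bethe equations $\mathfrak a(w_j)=-1$. Then $|\w\rangle$ and $\langle\w|$ are eigenvectors of $T(z)$ with eigenvalue $\mathsf a(z)(1+\mathfrak a(z))\prod_lf(w_l,z)$. Slavnov's formula \cite{Sla} states that, up to a factor independent of $\z$,
\begin{equation}\label{eq:slavnov}
\langle\w|\z\rangle\propto\frac{\prod_j\mathsf a(z_j)\prod_{j,l}[\gamma+z_j-w_l]}{\prod_{j<l}[z_j-z_l]}\det\mathsf M,
\end{equation}
where $\mathsf M$ has columns $\mathsf m(z_j)$, and $\mathsf m(z)_l=\mathsf t(w_l-z)-\mathfrak a(z)\mathsf t(z-w_l)$.

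Let $\z^{j\to u}$ be $\z$ with $z_j$ replaced by $u$, and set
\[
V_j(\z;u)=\frac{[\gamma]}{[z_j-u]}\,\frac{\mathsf a(z_j)\prod_{l\ne j}f(z_l,z_j)}{\mathsf a(u)\prod_lf(z_l,u)}\,|\z^{j\to u}\rangle .
\]
Then, at $\phi=0$,
\begin{align}
A(u)|\z\rangle&=\mathsf a(u)\prod_lf(z_l,u)\Big(|\z\rangle-\sum_jV_j(\z;u)\Big),\label{eq:action}\\
\partial_{\xi_L}|\z\rangle&=-\sum_j\ct(z_j-\xi_L)\big(|\z\rangle-V_j(\z;\xi_L)\big).\label{eq:dxi}
\end{align}
The first formula is standard. For the second we use the two-site decomposition of Bethe vectors, in which a tilde refers to the first $L-1$ sites:
\begin{align*}
|\z\rangle={}&\prod_l[z_l-\xi_L]\,\widetilde{|\z\rangle}\otimes|{+}\rangle\\
&+\sum_j[\gamma]\,\tilde{\mathsf a}(z_j)\prod_{l\ne j}[z_l-\xi_L]f(z_l,z_j)\,\widetilde{|\z\setminus z_j\rangle}\otimes|{-}\rangle .
\end{align*}
Setting $z_j=\xi_L$ shows that the $j$th summand is $V_j(\z;\xi_L)$, and \eqref{eq:dxi} follows by differentiation.

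Let $y(\z;u)=\mathsf M^{-1}\mathsf m(u)$ and $y(u)=y(\w;u)$, and let $\varpi(z)=\prod_l[\gamma+z-z_l]/[\gamma+z-w_l]$. From \eqref{eq:slavnov} and Cramer's rule,
\begin{gather}
\frac{\langle\w|V_j(\z;u)\rangle}{\langle\w|\z\rangle}=\frac{\varpi(z_j)}{\varpi(u)}\,y_j(\z;u),\label{eq:ratio}\\
y_l(u)\,y_j(\w^{l\to u};v)=\begin{cases}y_l(u)y_j(v)-y_j(u)y_l(v)&\text{if }j\ne l,\\ y_l(v)&\text{if }j=l.\end{cases}\label{eq:cramer}
\end{gather}

We use two facts about the roots. By \cite{YY}, $\Omega\propto|\w\rangle$ with $w_j=\frac\gamma2+i\lambda_j$, where the $\lambda_j$ are real, symmetric about $0$, and satisfy $N(\lambda_j)=j$. Here $N(0)=(n+1)/2$ and
\[
\mathfrak a(\tfrac\gamma2+i\lambda)=-e^{2\pi iN(\lambda)},\qquad N'=\frac L{2\pi}F_0-\sum_lK(\cdot-\lambda_l).
\]
By \cite{Koz} (see also \cite{DKKMT}), $L^{-1}\sum_j\delta_{\lambda_j}$ converges weakly to the measure with density $F_0^\dr/2\pi$ on $[-q,q]$.

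It follows that $N/L$ converges to a strictly increasing function, that $\lambda_n\to q$, and that $N'/L\to F_0^\dr/2\pi$ in a complex neighborhood of $[-q,q]$. In particular the roots have spacing of order $1/L$. \emph{At finite $L$ we define all dressed quantities with $\lambda_n$ in place of $q$.} With this convention,
\[
\sum_l\frac{G(\lambda_l)}{N'(\lambda_l)}=\int_{-q}^qG+O(\|G\|_{C^1}/L).
\]
Thus $(\delta_{lj}+K(\lambda_j-\lambda_l)/N'(\lambda_l))$ is a quadrature approximation of an invertible operator with smooth kernel, and its inverse is bounded in $\ell^2$.

Consider a variation $\delta$ of the parameters that changes $\log\mathfrak a(\frac\gamma2+i\lambda)$ by $-F(\lambda)$ when the roots are held fixed. We have $F=2$ for $\partial_\phi$ and $F=F_{\xi_x}$ for $\partial_{\xi_x}$. Differentiating the Bethe equations gives $N'(\lambda_j)\delta\lambda_j=-\delta N(\lambda_j)$, and hence
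\begin{equation}\label{eq:shift}
\delta N=\frac i{2\pi}F+\sum_lK(\cdot-\lambda_l)\delta\lambda_l=\frac i{2\pi}F^\dr+O(\|F\|_{C^1}/L).
\end{equation}
A second differentiation gives $\partial_\phi^2\lambda_j=O(L^{-2})$.

Below, $U=(-\epsilon,\gamma+\epsilon)+i(-\epsilon,\epsilon)$, where $\epsilon$ is independent of $L$ and is decreased finitely many times. We put $d(u)=|\Re u-\gamma/2|$, and $p$ denotes an integer that may change from line to line. The following principle removes singularities on the line of the roots.
\begin{itemize}
\item[(M)] A holomorphic function on $U$, possibly vector valued, that is $O(d(u)^{-p})$ is $O(1)$ on a smaller such rectangle.
\end{itemize}
To see this, multiply by $((u-\gamma/2)^2+\epsilon^2/4)^p$ and apply the maximum principle on the rectangle with parameter $\epsilon/2$.

\begin{lemma}\label{lem:analytic}
On $U$ the function $\Lambda$ has no zeros, $s_L-s$ and $\partial_\phi^2\log\Lambda$ are $O(1/L)$, and $\|(1-\tau(u))\Psi\|=O(1)$.
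\end{lemma}

\begin{proof}
We claim that $|\mathfrak a(u)|\le e^{-c_0Ld(u)}$ on the left half of $U$, for some $c_0>0$. Near the line this follows from the behavior of $N'$. For $u=\frac\gamma2-x$ with $0<x<\frac\gamma2$,
\[
\Big|\frac{f(u,w_l)}{f(w_l,u)}\Big|=\Big|\frac{[\gamma+x+i\lambda_l]}{[\gamma-x-i\lambda_l]}\Big|\le\max\Big(1,\frac{|[\gamma+x]|}{[\gamma-x]}\Big)\le\frac{[\gamma-u]}{[u]} .
\]
As $n<L/2$, the claim follows by equicontinuity of the factors. Up to a constant, it persists when one or two factors are omitted. It therefore also applies to $\partial_\phi\mathfrak a$ and $\partial_\phi^2\mathfrak a$, and it shows that $\mathsf m(u)_l/(1+\mathfrak a(u))=O(d(u)^{-p})$. The right half of $U$ is symmetric.

On the line, the zeros of $1+\mathfrak a$ are the roots. They are simple and cancel the poles of $f$, so $\Lambda\ne0$ on $U$. Differentiating the eigenvalue and using \eqref{eq:shift}, we see that $L(s_L-s)$ and $L\,\partial^2_\phi\log\Lambda$ are $O(d(u)^{-p})$. Now apply (M).

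By \eqref{eq:first} and (M), it remains to show that $\|A(u)\Omega\|/|\Lambda(u)|=O(d(u)^{-p})$. With $v=\gamma-\bar u$ we have $A(u)^*=T(v)-A(v)$. By \eqref{eq:action} and \eqref{eq:ratio}, $\langle A(u)\rangle/\Lambda(u)=(1-\sum_jy_j(u))/(1+\mathfrak a(u))$, and $\langle A(v)A(u)\rangle/\Lambda(u)\Lambda(v)$ equals
\[
\frac{1-\sum_jy_j(v)-\sum_l\frac{[w_l-v]}{[u-v]}\,y_l(u)\big(\varpi(v)-\sum_j\varpi(z_j)y_j(\z;v)\big)\big|_{\z=\w^{l\to u}}}{(1+\mathfrak a(u))(1+\mathfrak a(v))}.
\]
Since $A(u)$ and $A(v)$ commute, we may assume $\Re v<\gamma/2$ in this formula, and then the values of $\varpi$ are bounded. At $\z=\w$ we have $\mathsf M_{lj}=2\pi(N'(\lambda_l)\delta_{lj}+K(\lambda_j-\lambda_l))$, so $\|\mathsf M^{-1}\|=O(1/L)$. Hence $\|y(u)\|_1\le\sqrt n\|y(u)\|_2\lesssim|1+\mathfrak a(u)|d(u)^{-p}$, and \eqref{eq:cramer} finishes the proof.
\end{proof}

\subsection{The overlap estimate}
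Let $U_d=\{u\in U:\Re u<\gamma/2-d\}$ for small $d>0$.

\begin{proposition}\label{prop:overlap}
There is a function $\mathcal E(v,u)$, holomorphic and $O(d^{-p})$ for $u,-v\in U_d$, such that
\[
(\Psi_{-\bar v},\Psi_u)\qquad\text{and}\qquad\frac{\log L}{4\pi^2}\sum_\pm F_v^\dr(\pm q)F_u^\dr(\pm q)+\mathcal E(v,u)
\]
have the same Taylor coefficients at $0$ of order less than $L/2$ in each variable. The same holds when either vector, or both, is replaced by $\Psi$ and the corresponding $F$ by the constant $2$.
\end{proposition}

\begin{proof}
\emph{Step 1: an exact formula.} Take the $\xi_x$ small, imaginary and distinct. Let $v=\xi_{x'}$ and $u=\xi_x$ with $x\ne x'$, and put the site $x'$ last. Let $\delta$ be the derivative in $\xi_{x'}$, acting on the parameters and on $\w$, but not on $\z$. By \eqref{eq:slavnov}, \eqref{eq:dxi} and \eqref{eq:ratio}, the ratio $\mathcal L(\z)=(\delta\langle\w|)|\z\rangle/\langle\w|\z\rangle$ is given, up to a constant, by
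\begin{gather*}
\mathcal L(\z)=\delta\log\det\mathsf M+\sum_j\ell(z_j)-\sum_j\ct(z_j-v)\frac{\varpi(z_j)}{\varpi(v)}y_j(\z;v),\\
\ell(z)=\mathsf t(z-v)-\sum_l\ct(\gamma+z-w_l)\,\delta w_l .
\end{gather*}
Let $\delta'=\sum_j(\partial_{\xi_x}w_j)\partial_{z_j}$. Exchanges of sites preserve Bethe vectors, so by \eqref{eq:dxi} the vector $\Psi^{[x]}$ corresponds to $\delta'|\z\rangle+\sum_l\ct(w_l-u)V_l(\z;u)$ at $\z=\w$. For imaginary parameters $\langle\w|$ is proportional to the adjoint of $|\w\rangle$, so its complex derivative corresponds to $-(\Psi^{[x']})^*$. Therefore
\begin{equation}\label{eq:exact}
-(\Psi_{-\bar v},\Psi_u)=\delta'\mathcal L(\w)+\sum_l\ct(w_l-u)\,y_l(u)\big(\mathcal L(\w^{l\to u})-\mathcal L(\w)\big).
\end{equation}

The right side makes sense for general $u$ and $v$. We define the two variations by \eqref{eq:shift} with $F_v$ and $F_u$, and we replace $\mathfrak a(u)$ and $\mathfrak a(v)$ by their value $0$ at the column parameters. Step~3 shows that the result is holomorphic. Both sides of \eqref{eq:exact} are continuous in $\xi$, and they agree at $(v,u)=(\xi_{x'},\xi_x)$ for all $x'\le L/2<x$. Taking divided differences and letting $\xi\to0$, we find that their Taylor coefficients of order less than $L/2$ agree at $\xi=0$.

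It remains to estimate the right side at $\xi=0$ for $u,-v\in U_d$. In the rest of the proof, implicit constants may contain a factor $d^{-p}$.

\emph{Step 2: the determinant.} Write $z_j=\frac\gamma2+i\zeta_j$ and $\theta_j=N(\zeta_j)-j$. Then
\[
\mathsf M_{lj}=2\pi K(\zeta_j-\lambda_l)+(e^{2\pi i\theta_j}-1)\,\mathsf t(i(\zeta_j-\lambda_l)).
\]
The function $r(\lambda,\zeta)=\mathsf t(i(\zeta-\lambda))-N'(\lambda)/(i(N(\zeta)-N(\lambda)))$ is holomorphic and bounded near $[-q,q]^2$. We obtain $\mathsf M_{lj}=2\pi N'(\lambda_l)(\mathsf C+\mathsf E)_{lj}$, where
\[
\mathsf C_{lj}=\int_0^1e^{2\pi i(j-l+\theta_j)t}dt,\qquad
\mathsf E_{lj}=\frac{2\pi K(\zeta_j-\lambda_l)+(e^{2\pi i\theta_j}-1)r(\lambda_l,\zeta_j)}{2\pi N'(\lambda_l)} .
\]
The factors $N'(\lambda_l)$ do not depend on $\z$ and are killed by $\delta'$. At $\z=\w$ we have $\theta_j=0$ and $\mathsf C=I$. By \eqref{eq:shift}, the sequences
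\[
x_j=\delta\theta_j=\tfrac i{2\pi}F_v^\dr(\lambda_j)+O(1/L),\qquad x_j'=\delta'\theta_j=-\tfrac i{2\pi}F_u^\dr(\lambda_j)+O(1/L)
\]
have increments $O(1/L)$, and $\delta'\delta\theta_j=O(1/L)$.

The derivatives of $\mathsf C$ are bounded in operator norm, being products of bounded diagonal matrices and Toeplitz matrices with bounded symbols. A matrix $L^{-1}(G(\lambda_l,\lambda_j))$ has trace norm $O(\|G\|_{C^2})$, as one sees by expanding $G$ in a Fourier series. So $\mathsf E$, $\delta\mathsf E$, $\delta'\mathsf E$ and $\delta'\delta\mathsf E$ are bounded in trace norm. Since $(I+\mathsf E)^{-1}$ is bounded, $\delta'\delta\log\det(I+\mathsf C^{-1}\mathsf E)=O(1)$. On the other hand,
\begin{align*}
\delta'\delta\log\det\mathsf C&=\operatorname{tr}\delta'\delta\mathsf C-\operatorname{tr}(\delta\mathsf C\,\delta'\mathsf C)
=-\frac{\pi^2}3\sum_jx_jx_j'+\sum_{j\ne l}\frac{x_jx_l'}{(j-l)^2}+O(1)\\
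&=-\sum_{j=1}^nx_jx_j'\sum_{l\in\mathbb Z\setminus[1,n]}\frac1{(j-l)^2}-\frac12\sum_{j\ne l}\frac{(x_j-x_l)(x_j'-x_l')}{(j-l)^2}+O(1)\\
&=-(x_1x_1'+x_nx_n')\log L+O(1).
\end{align*}
This is the main term.

\emph{Step 3: the other terms.} By Step~2, $\|\mathsf M^{-1}\|=O(1/L)$, while $\delta\mathsf M$ and $\delta'\mathsf M$ have norm $O(L)$. Hence $y(u)$, $y(v)$, $\delta y(u)$ and $\delta'y(\z;v)$ have $\ell^2$ norm $O(L^{-1/2})$, and so $\ell^1$ norm $O(1)$. As $\delta'z_j=O(1/L)$, the rest of $\delta'\mathcal L(\w)$ is $O(1)$.

In the $l$th summand of \eqref{eq:exact}, the determinants contribute $\ct(w_l-u)\,\delta y_l(u)$, because the replacement multiplies $\det\mathsf M$ by $y_l(u)$. For $\z=\w^{l\to u}$ we have $\varpi(z)=[\gamma+z-u]/[\gamma+z-w_l]$. All denominators that occur are $\gtrsim d$ in modulus, except for $[u-v]$. The latter appears in the combination
\[
\ct(u-v)\Big(y_l(u)-\frac{\varpi(u)}{\varpi(v)}y_l(v)\Big),
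\]
whose singularity is removable. By \eqref{eq:cramer}, and Cauchy's estimate near $u=v$, the sum over $l$ is $O(1)$.

For $\Psi$ the proof is the same with $F=2$. The terms coming from \eqref{eq:dxi} are then absent, since $|\z\rangle$ does not depend on $\phi$.
\end{proof}

\subsection{Saturation of the sum rule}
On the joint spectrum of the $\tau(u)$, define
\[
W(u)=\frac{1-\tau(u)}{1-e^{ik}},\qquad\varepsilon=\min\Big(1,\ \sup_{u\in U}|W(u)-\omega_{\sgn k}(u)|\Big),
\]
with $\varepsilon=1$ when $k=0$. Let $\Phi=\frac{2Z}{i\mathsf f\mathsf v}\Psi_0'$.

\begin{proposition}\label{prop:spectral}
The following quantities are bounded uniformly in $L$:
\begin{equation}\label{eq:three}
\|\Phi-\sgn(k)\Psi\|^2,\qquad\sum_{k\ne0}\Big(\|\Pi_k\Psi\|-\sqrt{\frac{\pi\kappa}{2L|k|}}\Big)^2,\qquad\int\varepsilon^2d\nu .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:overlap}, both $\|\Psi\|^2$ and $\|\Phi\|^2$ equal $\frac\kappa2\log L+O(1)$, and $\|\Psi_0-\frac{\mathsf f}{2Z}\Psi\|=O(1)$. By Lemma~\ref{lem:analytic} and \eqref{eq:sprime}, $s_L''(0)=-\frac2\pi Z\mathsf f\mathsf v+O(1/L)$. So Lemma~\ref{lem:sum} gives
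\begin{equation}\label{eq:cross}
(\Psi,\Pi_k\Phi)=\frac{\pi\kappa}{2Lk}+O(1/L),\qquad k\ne0 .
\end{equation}
Summing over $k$ yields $(\sgn(k)\Psi,\Phi)=\frac\kappa2\log L+O(1)$. The logarithms cancel, and
\[
\|\Phi-\sgn(k)\Psi\|^2+\|\Pi_0\Psi\|^2=O(1).
\]
Using \eqref{eq:cross} again, $\|\Pi_k\Psi\|$ differs from $\sqrt{\pi\kappa/(2L|k|)}$ by at most $\|\Pi_k(\Phi-\sgn(k)\Psi)\|+O(L^{-1/2})$. This bounds the second quantity.

For the third, fix a joint orthonormal eigenbasis. Let $\mathcal G$ be the set of basis vectors with $k\ne0$ along which the coordinates satisfy $|\Psi_0-\frac{\mathsf f}{2Z}\Psi|\le\frac{\mathsf f}{4Z}|\Psi|$. The complement of $\mathcal G$ has bounded $\nu$-mass, and on $\mathcal G$ the coordinates of $\Psi_0$ and $\Psi$ are comparable. By the mean value inequality in each coordinate, it is enough to bound on $U$ the holomorphic function
\[
\Theta(u)=\mathbf 1_{\mathcal G}\big(W(u)-\omega_{\sgn k}(u)\big)\Psi_0 .
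\]
By the bounds above, $\Theta(u)$ differs by $O(1)$ from $\mathbf 1_{\mathcal G}\tilde\Psi_u$, where
\[
\tilde\Psi_u=\Psi_u-\frac{\omega_+(u)+\omega_-(u)}2\Psi_0-\frac{\omega_+(u)-\omega_-(u)}{2i\mathsf v}\Psi_0' .
\]
For this combination the logarithmic term in Proposition~\ref{prop:overlap} vanishes.

Let $\psi$ be a conformal map of the unit disc onto $U_d$ with $\psi(0)=0$. By Cauchy's estimate for $\mathcal E$, the Taylor coefficients of $\zeta\mapsto\mathbf 1_{\mathcal G}\tilde\Psi_{\psi(\zeta)}$ of order less than $L/2$ have norm $O(d^{-p})$. The others have norm $O(L)$, by Lemma~\ref{lem:analytic} and because $|k|\ge2\pi/L$ on $\mathcal G$. Hence
\[
\|\mathbf 1_{\mathcal G}\tilde\Psi_{\psi(\zeta)}\|\lesssim\frac{d^{-p}+L|\zeta|^{L/2}}{1-|\zeta|}\lesssim\frac{d^{-p}}{(1-|\zeta|)^2}.
\]
Away from the corners $\psi$ is bi-Lipschitz. Taking $d$ to be a small multiple of $d(u)$, we get $\|\Theta(u)\|\lesssim d(u)^{-p}$ on the left half of a smaller rectangle.

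The same bound holds on the right half, since $W(\gamma-\bar u)=-e^{-ik}\overline{W(u)}$, $\omega_\pm(\gamma-\bar u)=-\overline{\omega_\pm(u)}$ and $\|(1-e^{ik})\Psi_0\|\le\|\mathsf h_0\|$. We conclude by (M).
\end{proof}

\section{The infinite volume limit}

In this section we prove Theorem~\ref{thm:gff}. We work on the cylinder and let $L\to\infty$ before any other limit. Limit points of $\mu_L$ are translation invariant Gibbs measures, and their slope is given by Lemmas~\ref{lem:var} and~\ref{lem:analytic}.

\subsection{Growth of the variance}
The next statement contains part $(i)$ of Theorem~\ref{thm:gff}.

\begin{proposition}\label{prop:variance}
In Lemma~\ref{lem:var}, let the $u_j$ belong to a fixed finite subset of $(0,\gamma)$, and let $R=|x|+y\ge2$. Then every limit point of the variance as $L\to\infty$ equals $\kappa\log R+O(\sqrt{\log R})$.
\end{proposition}

\begin{proof}
The terms $\partial_\phi^2\log\Lambda$ vanish in the limit. If $\varepsilon$ and $|k|$ are below a small constant, then $|1-\tau(u_j)|\lesssim|k|$ and $|\tau(u_j)|\le e^{-c_0|k|}$, because $\Im\omega(u_j)>0$. By Proposition~\ref{prop:spectral}, the rest of the spectrum has bounded $\nu$-mass, and so does every dyadic range of $|k|$. We may therefore replace $\prod_j\tau(u_j)$ by $\mathbf 1_{y|k|\le1}$ at a cost $O(1)$.

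The integrand is now a bounded nonnegative function of $k$. Replacing $\|\Pi_k\Psi\|^2$ by $\pi\kappa/(2L|k|)$ changes the square root of the integral by $O(1)$. What remains converges to
\[
\kappa\int_0^\pi(1-\mathbf 1_{yk\le1}\cos kx)\frac{dk}k=\kappa\log R+O(1).\qedhere
\]
\end{proof}

\subsection{Convergence of the covariance}
From now on $u$ is fixed, $\omega=\omega(u)$, and $\tau=\tau(u)$ when no argument is shown. A bounded part of $\nu$ might accumulate at $k=0$, and we first show that such a part is not damped.

\begin{lemma}\label{lem:atom}
$\lim_{\eta\to0}\limsup_{L\to\infty}\int_{|k|\le\eta}(1-|\tau|)\,d\nu=0$.
\end{lemma}

\begin{proof}
For $k\ne0$ let $\hat\sigma=\sum_xe^{ikx}\sigma_x$, so that $\hat\sigma\Omega=L(1-e^{ik})\Pi_k\Psi$. By locality, $[\hat\sigma^*,[Q_r,\hat\sigma]]$ has norm $O(Lk^2)$. Its expectation shows that $(\Psi,(\Pi_k+\Pi_{-k})Q_r\Psi)=O(1/L)$.

For $k=0$, conjugate by $e^{-\phi\sum_xx\sigma_x/L}$. This spreads the twist evenly over the bonds and replaces $\Psi$ by $\Pi_0\Psi$. The second $\phi$-derivative of $(\log T)^{(r)}(0)$ now has norm $O(1/L)$, and that of its eigenvalue is $O(1/L)$ by Lemma~\ref{lem:analytic}. Expanding as in Lemma~\ref{lem:var} gives $(\Psi,\Pi_0Q_r\Psi)=O(1/L)$. Thus
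\begin{equation}\label{eq:fsum}
\int_{|k|\le\eta}Q_r\,d\nu=O(\eta+1/L).
\end{equation}
Also $\|Q_r\Psi\|=O(1)$, by first order perturbation with the twist on a single bond.

On $\{\varepsilon<1\}$ both $1-\tau$ and $Q_r$ are $O(|k|)$, so this set contributes $O(\eta)$ to the integrals in the lemma and in \eqref{eq:fsum}. The restriction of $\nu$ to $\{\varepsilon=1\}$ has bounded mass. By Lemma~\ref{lem:analytic} it is tight as a measure on holomorphic functions $\tau(\cdot)$ on $U$. For any limit point $\nu'$, \eqref{eq:fsum} and the $L^2$ bound give $\int_{k=0}\Re Q_r\,d\nu'=0$ for all $r$. Since $\log|\tau(v)|=\sum_r\Re Q_r\,v^r/r!\le0$ for small $v>0$, induction on $r$ shows that every $\Re Q_r$ vanishes $\nu'$-a.e.\ on $\{k=0\}$. There $|\tau(\cdot)|=1$ on all of $[0,\gamma]$ by analyticity.
\end{proof}

Each quantity in \eqref{eq:three} is the mass of a measure in the variable $k$, or in $(k,\tau)$ for the last one. We pass to a subsequence along which these three measures converge weakly, as does the momentum distribution of $\mathsf o_1\Omega$. The symbol $o(1)$ now refers to $L\to\infty$ followed by $R\to\infty$. By dominated convergence, continuous functions that are uniformly bounded and tend to zero pointwise as $R\to\infty$ have integral $o(1)$ against each of these measures.

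\begin{lemma}\label{lem:scaling}
Let $G_R(k,\tau)$ be continuous and uniformly bounded on $[-\pi,\pi]\times\{|\tau|\le1\}$. Assume that
\begin{itemize}
\item[(a)] $G_R\to0$ pointwise, except possibly where $k=0$ and $|\tau|<1$,
\item[(b)] $|G_R|\lesssim\min(R|k|,1/(R|k|))$ when $|1-\tau|$ is comparable to $|k|$,
\item[(c)] $G_R(k/R,e^{\zeta/R})\to G(k,\zeta)$ locally uniformly.
\end{itemize}
Then
\[
\int G_R\,d\nu=\frac\kappa4\int_{\mathbb R}G(k,ik\Re\omega-|k|\Im\omega)\frac{dk}{|k|}+o(1).
\]
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. By (a) and Lemma~\ref{lem:atom}, the set $\{\varepsilon\ge\eta\}$ contributes $o(1)$. On its complement, (b) allows us to restrict to $1/M\le R|k|\le M$ at a cost $O(1/M)$. There $R\log\tau=iRk\,\omega_{\sgn k}(u)+O(\eta M)+o(1)$. In this window the second and third measures in \eqref{eq:three} have mass $o(1)$, so the distribution of $Rk$ tends to $\frac\kappa4\frac{dk}{|k|}$. Let $\eta\to0$ and then $M\to\infty$.
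\end{proof}

\begin{proof}[Proof of part $(ii)$ of Theorem~\ref{thm:gff}]
Write the variable as $\sum_z\varphi_R(z)\bar h(z)$. By Lemma~\ref{lem:var} its variance is $\int G_R\,d\nu+o(1)$, where
\[
G_R=\sum_{z,z'}\varphi_R(z)\varphi_R(z')\Re(e^{ikx}\tau^y),\qquad(x,y)=\pm(z'-z),\quad y\ge0 .
\]
The hypotheses of Lemma~\ref{lem:scaling} follow from $\sum\varphi_R=0$ and summation by parts. It remains to use $\int_0^\infty\Re(e^{ik(x+\omega y)}-e^{-k})\frac{dk}k=-\log|x+\omega y|$.
\end{proof}

We record the analogous statements for lines. For real $g$ of bounded variation with $g(x)=O(|x|^{-5/2})$, let
\[
X_t(g)=\int\bar h(\lfloor Rx\rfloor,\lfloor Rt\rfloor)g(x)\,dx,\qquad\|g\|_*^2=\frac\kappa4\int|\hat g(k)|^2\frac{dk}{|k|},
\]
where $\hat g(k)=\int e^{-ikx}g(x)\,dx$. Let $P_t$ be the Fourier multiplier $e^{-itk\Re\omega-t|k|\Im\omega}$. It preserves this class among functions of integral zero. Let $\F_t$ be generated by the lines up to $\lfloor Rt\rfloor$.

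We identify a function $f$ of the line $0$ with the vector $f\Omega$. By \eqref{eq:first} and reflection, $\E[\bar h(x,y)-\bar h(x,0)\mid\F_0]$ is then $e^{-ikx}(\bar\tau^y-1)\Psi$. If $\int g=0$, \eqref{eq:line} and Lemma~\ref{lem:scaling} give
\begin{equation}\label{eq:regression}
\E X_0(g)^2=\|g\|_*^2+o(1),\qquad\E[X_t(g)\mid\F_0]=X_0(P_tg)+o(1)\ \text{ in }L^2 .
\end{equation}
For arbitrary $g$, Lemma~\ref{lem:var} and the identity $2\Re(1-\tau^y)-|1-\tau^y|^2=1-|\tau|^{2y}$ give in the same way
\begin{equation}\label{eq:noise}
\E\,\Var[X_t(g)\mid\F_0]=\frac\kappa4\int(1-e^{-2t|k|\Im\omega})|\hat g(k)|^2\frac{dk}{|k|}+o(1).
\end{equation}

\subsection{Gaussianity on a line}

\begin{proposition}\label{prop:line}
For all $\Delta<1$ and $g$ of integral zero, $X_0(g)$ converges in law to a centered Gaussian variable of variance $\|g\|_*^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:regression} we may assume that $\hat g\in C_c^\infty(\mathbb R\setminus\{0\})$. Up to a constant, $X=X_0(g)$ equals $\sum_xf(x/R)\sigma_x$, where $f(x)=\int_x^\infty g$. Let
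\[
J=\sum_xg^\sharp(x/R)\,\mathsf j_x,\qquad\widehat{g^\sharp}=-\frac{2Z}{\mathsf f\mathsf v}\frac{\hat g}{|k|}.
\]
Then $J^*=-J$. By Lemma~\ref{lem:sum} and the first bound in \eqref{eq:three},
\[
J\Omega=\hat g(Rk)\sgn(k)\Phi+o(1)=X\Omega+o(1).
\]
Write $\mathsf o(\psi)=R^{-1}\sum_x\psi(x/R)\mathsf o_x$. Up to errors $O(1/R)$ in operator norm,
\[
[X,J]=\mathsf o(f'g^\sharp),\qquad[X,Q_2]=\mathsf o(f'),\qquad[X,\mathsf o(\psi)]=0 .
\]
Hence $\chi(\theta)=\langle e^{i\theta X}\rangle$ satisfies
\[
\chi'(\theta)=\tfrac i2\langle[e^{i\theta X},J]\rangle+o(1)=-\tfrac\theta2\big(e^{-i\theta X}\Omega,\mathsf o(f'g^\sharp)\Omega\big)+o(1).
\]
The component of $\mathsf o(f'g^\sharp)\Omega$ along $\Omega$ is $\langle[X,J]\rangle+o(1)=2\|g\|_*^2+o(1)$. By Lemma~\ref{lem:sum}, the orthogonal component is $\widehat{f'g^\sharp}(Rk)Q_2\Psi$, and we show that it contributes $o(1)$.

Its part on $\{\varepsilon<1\}$ has norm $O(1/R)$, since $Q_2=O(|k|)$ there. The set $\{\varepsilon=1\}$ has bounded $\nu$-mass, so it contributes at most a constant times
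\[
\|Q_2e^{-i\theta X}\Omega\|=|\theta|\,\|\widehat{f'}(Rk)\,\mathsf o_1\Omega\|+O(1/R)=o(1).
\]
Here we used that $\widehat{f'}(Rk)\to0$ for every $k$, including $k=0$. Thus $\chi'=-\theta\|g\|_*^2\chi+o(1)$, locally uniformly in $\theta$.
\end{proof}

\subsection{Convergence to the free field}

\begin{proof}[Proof of part $(iii)$ of Theorem~\ref{thm:gff}]
By Lemma~\ref{lem:scaling}, the variable in the theorem is approximated in $L^2$ by finite sums of variables $X_t(g)$ with $\hat g\in C_c^\infty(\mathbb R\setminus\{0\})$. By the Markov property and Proposition~\ref{prop:line}, it suffices to prove for such $g$ that
\begin{equation}\label{eq:goal}
\E\big[e^{i(X_t(g)-X_0(P_tg))}\mid\F_0\big]\to e^{-\Sigma/2}\quad\text{in probability},
\end{equation}
where $\Sigma=\|g\|_*^2-\|P_tg\|_*^2$.

Cut $[0,t]$ into steps of length $\eta$, and put $\ell=\sqrt\eta$. We let $\eta\to0$ after the other limits, and in this proof $\lesssim$ ignores powers of $\log(1/\eta)$. Let $\E_r=\E[\,\cdot\mid\F_{(r-1)\eta}]$ and $Y_r(\psi)=X_{r\eta}(\psi)-\E_rX_{r\eta}(\psi)$. By \eqref{eq:regression},
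\[
X_t(g)-X_0(P_tg)=\sum_rY_r(g_r)+o(1),\qquad g_r=P_{t-r\eta}g .
\]
Let $I_j=[j\ell,(j+1)\ell)$ for $|j|\ell\le\log(1/\eta)$, and put $c_{rj}=g_r(j\ell)$ and $Y_{rj}=Y_r(\mathbf 1_{I_j})$. The limit in \eqref{eq:noise} at time $\eta$ is at most $D\eta\|g\|_2^2$, where $D=\pi\kappa\Im\omega$. We may therefore replace $Y_r(g_r)$ by $\sum_jc_{rj}Y_{rj}$.

\emph{Step 1: the blocks are nearly independent.} When $c\ge\max(a,b)$, minus the logarithm of the weight of a square is a sum of convex functions of the two diagonal height differences. So the FKG lattice condition holds, and given $\F_{(r-1)\eta}$ the heights above are positively associated. For the indicator of an interval $I$, the limit in \eqref{eq:noise} is $D\eta|I|$ up to an error $\lesssim\eta^2$. Compare the union of the $I_j$ with the halves of the $I_j$. It follows that the conditional covariances between distinct halves, which are nonnegative, have expected sum $\lesssim\eta^2/\ell$. The sum over $r$ of this bound tends to zero. By Newman's inequality \cite{New},
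\[
\sum_r\E\Big|\E_re^{i\sum_jc_{rj}Y_{rj}}-\prod_j\E_re^{ic_{rj}Y_{rj}}\Big|\to0 .
\]

\emph{Step 2: the Lindeberg condition.} Write $\mathbf 1_{I_j}=\psi+\ell\,\mathbf 1_{I'}$, where $I'\supset I_j$ has length one. The second part has $\E Y_r(\ell\mathbf 1_{I'})^2\lesssim\eta\ell^2$, and the sum of this over $r$ and $j$ tends to zero. The function $\psi$ has integral zero. So by \eqref{eq:regression} and Proposition~\ref{prop:line}, $Y_r(\psi)$ is asymptotically a difference of two Gaussian variables of variance $\lesssim\ell^2$, with convergence of their second moments. Hence the $Y_{rj}$ satisfy the Lindeberg condition, and in probability
\[
\prod_r\E_re^{i\sum_jc_{rj}Y_{rj}}-e^{-\Gamma/2}\to0,\qquad\text{where }\Gamma=\sum_{r,j}c_{rj}^2\,\E_rY_{rj}^2 .
\]

\emph{Step 3: $\Gamma$ concentrates.} By Step~1, $\E\Gamma\to\Sigma$. Also by Step~1, in $\Gamma$ we may replace $\mathbf 1_{I_j}$ by the function $\psi_j$ equal to $1$ and $-1$ on the two halves of $I_j$. Set
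\[
S_r=\sum_jc_{rj}^2X_{r\eta}(\psi_j)^2,\qquad S_r'=\sum_jc_{rj}^2X_{r\eta}(\psi_j-P_\eta\psi_j)X_{r\eta}(\psi_j+P_\eta\psi_j).
\]
We have $\sum_j\|\psi_j\|_*^2\lesssim\ell$ and $|c_{r+1,j}-c_{rj}|\lesssim\eta$. So \eqref{eq:regression} and summation by parts in $r$ give
\[
\Gamma=\sum_r(\E_rS_r-S_r)+\sum_rS_r'
\]
up to an error that tends to zero in $L^1$.

By Proposition~\ref{prop:line}, $S_r$ and $S_r'$ are uniformly integrable and converge in law to Gaussian quadratic forms. The Cauchy--Schwarz inequality bounds $\|\psi\|_*^2$ by a constant times the product of the $L^2$ norms of $\psi$ and of its primitive. So the Gram matrices of $(\psi_j)$ and $(\psi_j+P_\eta\psi_j)$ for $\|\cdot\|_*$ have norm $\lesssim\ell^2$. Moreover $\|\psi_j-P_\eta\psi_j\|_*^2\lesssim\eta^2$. By Wick's formula, the limits of $S_r$ and $S_r'$ have variances $\lesssim\ell^3$ and $\lesssim\ell\eta^2$.

The first sum above is a martingale. After truncating each $S_r$ at a high level, we see that its $L^1$ norm is asymptotically $\lesssim(\ell^3/\eta)^{1/2}$. The second sum deviates from its mean by $\lesssim\ell^{1/2}$ in $L^1$. Thus $\Gamma\to\Sigma$ in probability.

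We have shown that the product of the conditional characteristic functions tends to $e^{-\Sigma/2}$. Divide the exponential of the partial sums by the partial products, and stop before the modulus of the latter falls below $\frac12e^{-\Sigma/2}$. This is a bounded martingale, and \eqref{eq:goal} follows.
\end{proof}

\section{Delocalization at every slope}

\subsection{Exchanging rows}
Fix $q$ and $0<\alpha<\beta<\gamma$. For a finite word $\mathbf u$ in the letters $\alpha$ and $\beta$, consider the cylinder with a strip of rows whose parameters are given by $\mathbf u$, all other rows having parameter $\gamma/2$. Along one subsequence these measures converge, for all words, to horizontally invariant Gibbs measures $\mu_{\mathbf u}$. Let $p_{\mathbf u}$ be the law of the vertical increments in one column of the strip.

Since $\Omega$ is a common eigenvector, deleting the first or last letter of $\mathbf u$ gives a marginal of $p_{\mathbf u}$. Since the $T(u)$ commute for every twist, the joint law of the heights on the bottom and top lines of the strip is invariant under permutations of $\mathbf u$. Call a column \emph{frozen} if all its increments in the strip equal $+1$. This event is determined by the two boundary lines.

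\begin{lemma}\label{lem:frozen}
Under $\mu_{\mathbf u}$ there are almost surely frozen columns on both sides of the origin.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:variance} and the Lipschitz property, with probability tending to one we have $h(x,y)=mx+o(R)$ on the boundary of $[-R,R]^2$. Since $m<1$, such boundary values extend to a height function with a frozen column at the origin. That column is then frozen with positive conditional probability given the exterior of the box. By recurrence, the event that no column is frozen agrees almost surely with the tail event that only finitely many are. It therefore has probability zero, and recurrence finishes the proof.
\end{proof}

\begin{proposition}\label{prop:plane}
There is a translation invariant Gibbs measure with parameter $\beta-\alpha$ under which the increments along any path with steps $e_1$ and $e_2$ have law $p_{\mathbf u}$. Here $\mathbf u$ is obtained from the path by reading $e_1$ as $\alpha$ and $e_2$ as $\beta$.
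\end{proposition}

\begin{proof}
Let $\mathbf e_0,\mathbf e_\alpha,\mathbf e_\beta$ be the basis of $\mathbb Z^3$. Give a unit square spanned by $\mathbf e_v$ and $\mathbf e_{v'}$, $v<v'$, the weights with parameter $v'-v$. In a unit cube, the three faces at the corner $\mathbf e_\alpha$ and the three faces at the opposite corner have the same hexagonal boundary. The Yang--Baxter equation says that, for given heights on the hexagon, they have the same total weight.

A word with $M$ letters of each kind is a monotone path $\pi$ across the square $S=\{0\}\times[0,M]^2$, and its strip is $\mathbb Z\mathbf e_0+\pi$. Let $\pi_-=\beta^M\alpha^M$ and $\pi_+=\alpha^M\beta^M$. Sample the two boundary lines from their common law, and let $x_-<0<x_+$ be the nearest frozen columns. These data fix the heights on the boundary of the surface
\[
([x_-,0]\mathbf e_0+\pi_-)\ \cup\ S\ \cup\ ([0,x_+]\mathbf e_0+\pi_+).
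\]
Sample the interior heights with probability proportional to the weights. The resulting configuration on $S$ is a mixture of Gibbs distributions.

Now fix $\pi$. By the Yang--Baxter equation, we can push the squares of $S$ between $\pi$ and $\pi_\pm$, one at a time, to the column $x_\pm$. There each of them has all its heights determined and has weight $[\gamma-\beta+\alpha]$, so it can be removed. These moves do not change the law of the heights on $\pi$, and they end with the surface $[x_-,x_+]\mathbf e_0+\pi$. By the Gibbs property of $\mu_\pi$, the increments along $\pi$ have law $p_\pi$.

To conclude, center $S$ at a uniformly chosen point and take a limit point as $M\to\infty$.
\end{proof}

\subsection{The range of slopes}

\begin{lemma}\label{lem:slopes}
Every $\mathbf s\in(-1,1)^2\setminus\{0\}$ equals $(s(\alpha),s(\alpha+u))$ for some $q$ and $\alpha$.
\end{lemma}

\begin{proof}
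By Lemma~\ref{lem:dress}, $s$ decreases continuously from $m$ to $-m$ on $[0,\gamma]$. For each argument it is continuous in $q$, by \eqref{eq:def} and symmetry, and so it is jointly continuous. Consider the closed curves $\alpha\mapsto(s(\alpha),s(\alpha+u))$, $\alpha\in\mathbb R/2\gamma\mathbb Z$.

As $q\to q_*$ they shrink to the origin, so they eventually have winding number zero about $\mathbf s$. As $q\to0$, $|s|\to1$ locally uniformly off $\frac\gamma2+\gamma\mathbb Z$. Since $\alpha$ and $\alpha+u$ cannot both be near this set, the curves eventually avoid the segment from $0$ to $\mathbf s$. They are odd under $\alpha\mapsto\alpha+\gamma$, so their winding number about $0$, and hence about $\mathbf s$, is odd. Some intermediate curve therefore passes through $\mathbf s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deloc}]
Take $q$ and $\alpha$ from Lemma~\ref{lem:slopes}. Replacing $h$ by $-h$ if necessary, we may assume that $\alpha\in[0,\gamma)$. If $\alpha\ge\gamma-u$, we pass to the pair $(\alpha+u-\gamma,\alpha)$ by a rotation through $\pi/2$, which exchanges $a$ and $b$. So we may assume that $0\le\alpha<\beta=\alpha+u<\gamma$. For $\alpha=0$ let $\mu$ be as in Theorem~\ref{thm:gff}, and otherwise as in Proposition~\ref{prop:plane}. The slope is then $\mathbf s$, and Proposition~\ref{prop:variance} gives $(i)$ in the first and third quadrants.

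$(ii)$ The upper bound follows from $(i)$ and the triangle inequality. For $z\in[-R,R]^2$ let $Y_z=\bar h(z)-R^{-1}\sum_{j=1}^R\bar h(2R+j,2R)$. By $(i)$ and polarization,
\[
2\,\E[Y_zY_{z'}]=\kappa\log R-V(z-z')+O(\sqrt{\log R}).
\]
Let $z$ run over one horizontal line of the box. By $(i)$ again, any sum $\sum_z\pm Y_z$ has variance $O(R^2\sqrt{\log R})$. The Cauchy--Schwarz inequality gives $\sum_z|\E[Y_0Y_z]|=O(R(\log R)^{3/4})$, and we sum over the lines.

$(iii)$ As $V$ is logarithmic, almost every component has slope $\mathbf s$. Let
\[
X_R=\int\bar h(0,\lfloor Ry\rfloor)g(y)\,dy,\qquad g=\mathbf 1_{[1,2]}-\mathbf 1_{[2,3]},
\]
and let $I$ be the event that $X_R\to0$. In a component of bounded variance, the centered increments along the vertical axis form an $L^2$ coboundary, so $I$ holds almost surely by the ergodic theorem. It therefore suffices to show that $\mu(I)=0$.

The vertical axis has the same law under $\mu$ as under a cylinder limit with parameter $\beta$, and we work under the latter. Up to null sets, $I$ is invariant under vertical shifts, and hence belongs to $\F_0$. Since $X_R$ is bounded in $L^2$ by Lemma~\ref{lem:scaling}, we get $\mathbf 1_I\,\E[X_R\mid\F_0]\to0$ in $L^1$.

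On the other hand, the function $\int g(y)e^{-iyk\Re\omega-y|k|\Im\omega}dy$, with $\omega=\omega(\beta)$, is a nonzero element of $L^2(dk/|k|)$. Approximate it by $\hat\psi\in C_c^\infty(\mathbb R\setminus\{0\})$. As in \eqref{eq:regression}, $\E[X_R\mid\F_0]$ is then close in $L^2$ to $X_0(\psi)$. This bound passes from the cylinder to the limit by testing against local functions. By Proposition~\ref{prop:line}, $\E[X_R\mid\F_0]$ converges in law to a nondegenerate Gaussian variable. Such a variable has no atom at $0$, so $\mu(I)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, \emph{Conformal invariance of the six-vertex model's height function}, arXiv:2610.07454.
\bibitem{Bax} R. J. Baxter, \emph{Solvable eight-vertex model on an arbitrary planar lattice}, Phil. Trans. Roy. Soc. London A \textbf{289} (1978).
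\bibitem{BIK} N. M. Bogoliubov, A. G. Izergin and V. E. Korepin, \emph{Critical exponents for integrable models}, Nuclear Phys. B \textbf{275} (1986).
\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, \emph{Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$}, arXiv:1611.09877.
\bibitem{DKMO} H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara, \emph{Delocalization of the height function of the six-vertex model}, J. Eur. Math. Soc. \textbf{26} (2024).
\bibitem{DKKMT} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, \emph{On the six-vertex model's free energy}, Comm. Math. Phys. \textbf{395} (2022).
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.
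\bibitem{DLM} H. Duminil-Copin, J.-H. Li and I. Manolescu, \emph{Universality for the random-cluster model on isoradial graphs}, Electron. J. Probab. \textbf{23} (2018).
\bibitem{GMT} A. Giuliani, V. Mastropietro and F. L. Toninelli, \emph{Non-integrable dimers: universal fluctuations of tilted height profiles}, Comm. Math. Phys. \textbf{377} (2020).
\bibitem{GL} A. Glazman and P. Lammers, \emph{Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models}, arXiv:2306.01527.
\bibitem{GP} A. Glazman and R. Peled, \emph{On the transition between the disordered and antiferroelectric phases of the 6-vertex model}, arXiv:1909.03436.
\bibitem{Hal} F. D. M. Haldane, \emph{General relation of correlation exponents and spectral properties of one-dimensional Fermi systems}, Phys. Rev. Lett. \textbf{45} (1980).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. \textbf{163} (2006).
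\bibitem{KKMST} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, \emph{On the thermodynamic limit of form factors in the massless XXZ Heisenberg chain}, J. Math. Phys. \textbf{50} (2009).
\bibitem{KMT} N. Kitanine, J. M. Maillet and V. Terras, \emph{Correlation functions of the XXZ Heisenberg spin-$\frac12$ chain in a magnetic field}, Nuclear Phys. B \textbf{567} (2000).
\bibitem{KBI} V. E. Korepin, N. M. Bogoliubov and A. G. Izergin, \emph{Quantum inverse scattering method and correlation functions}, Cambridge University Press, 1993.
\bibitem{Koz} K. K. Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. \textbf{357} (2018); arXiv:1508.05741.
\bibitem{Lis} M. Lis, \emph{On delocalization in the six-vertex model}, Comm. Math. Phys. \textbf{383} (2021), 1181--1205.
\bibitem{Lus} M. L\"uscher, \emph{Dynamical charges in the quantized renormalized massive Thirring model}, Nuclear Phys. B \textbf{117} (1976).
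\bibitem{New} C. M. Newman, \emph{Normal fluctuations and the FKG inequalities}, Comm. Math. Phys. \textbf{74} (1980).
\bibitem{OAI} OpenAI, \emph{The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$}, preprint, September 2026, github.com/openai/math.
\bibitem{Poz} B. Pozsgay, \emph{Algebraic construction of current operators in integrable spin chains}, Phys. Rev. Lett. \textbf{125} (2020).
\bibitem{Rig} P. Rigas, \emph{From logarithmic delocalization of the six-vertex height function under sloped boundary conditions to weakened crossing probability estimates for the Ashkin--Teller, generalized random-cluster, and $(q_\sigma,q_\tau)$-cubic models}, arXiv:2211.14934.
\bibitem{She} S. Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).
\bibitem{Sla} N. A. Slavnov, \emph{Calculation of scalar products of wave functions and form factors in the framework of the algebraic Bethe ansatz}, Theoret. and Math. Phys. \textbf{79} (1989).
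\bibitem{YY} C. N. Yang and C. P. Yang, \emph{One-dimensional chain of anisotropic spin-spin interactions I, II}, Phys. Rev. \textbf{150} (1966).
\end{thebibliography}
\end{document}
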